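# Refined topological recursion computes Virasoro conformal blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct refined topological recursion for quadratic differentials with simple zeros on an arbitrary compact Riemann surface. We prove that its free energies give, to all orders, the large-weight expansion of Virasoro conformal blocks, for every central charge, genus and pants decomposition. The normalizing constant is a sum over pairs of pants, which we evaluate. This proves the Kidwai–Osuga conjecture on refined BPS structures and, for simple zeros, Osuga's existence and variational conjectures. It also identifies the recursion on the pure SU(2) Seiberg–Witten curve with Nekrasov's partition function in a general Ω-background.

## 1. Introduction

### 1.1 Previous results

Refined topological recursion is a one-parameter deformation of the recursion of [EO], proposed by Chekhov and Eynard [CE]. We address three questions about it.

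**Existence.** Kidwai and Osuga [KO1] established the recursion on a class of genus-zero spectral curves. Osuga [O1] formulated it for all hyperelliptic curves. He proved that it is well defined when the curve is rational or 2g−2+n=1, and conjectured this in general. He also proved the variational formula for rational curves and conjectured it in general [O2].

**Hypergeometric curves.** Kidwai and Osuga [KO2] conjectured a formula for the free energies of the nine hypergeometric curves in terms of refined BPS structures. They proved it for the four curves without double poles. The unrefined case is in [IKT]. The correlators of the classical β-ensembles were related to the recursion in [CDO].

**Conformal blocks.** Following [AGT, DV, KPW], the recursion on a Seiberg–Witten curve is expected to compute conformal blocks and Nekrasov functions.

- The leading order is Nekrasov's conjecture, proved in [NO, NY]. Recent comparisons at the next order are in [R1, R2].
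- Whittaker vectors are computed by recursions on genus-zero "half" curves [BBCC, BCU].
- The unrefined analogue for toric mirror curves is the remodeling theorem [FLZ].
- Semiclassical exponentiation of general blocks is shown in [R3].

I know of no earlier all-order proof, at general central charge, for a spectral curve of positive genus.

Theorems A, B and C below answer these questions. The idea of reading Virasoro Ward identities as loop equations is known (see [DV, CER]), as is the link between three-point functions and Selberg's integral [SW]. All series in ħ below are formal.

### 1.2 Setting

Fix $Q\in\mathbb C$ and put $\epsilon=\hbar Q$. Let $X$ be a compact connected Riemann surface with an atlas whose transition maps are Möbius. All coordinates $x$ belong to this atlas.

Let $\varphi$ be a meromorphic quadratic differential with simple zeros, having at least one zero or pole of odd order. Let $\Sigma\to X$ be the double cover on which $\varphi=\lambda^2$, with $\lambda=y\,dx$ and involution $\sigma$. Write $R$ for the ramification points, $S$ for the poles of $\lambda$, and $R^*=R\setminus S$. The odd part of a differential is $\xi^-=(\xi-\sigma^*\xi)/2$.

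If $\varphi$ has a pole of order $k$ at $b$, put $d_b=\lceil k/2\rceil$. Put $d_b=0$ elsewhere, and let $D=\sum d_b[b]$. A quadratic differential is **$D$-regular** at $b$ if its pole order is at most $d_b$. Equivalently, its quotient by $\lambda$ is holomorphic above $b$.

Choose two further data:

- a Lagrangian subspace $\mathcal A\subset H_1(\Sigma,\mathbb Q)^-$, represented by odd cycles;
- an odd differential $\theta$, holomorphic except for simple poles on $S\setminus R$.

Let $K$ be the symmetric bidifferential that is odd in each variable, has zero $\mathcal A$-periods, has poles only on $p'=p$ and $p'=\sigma p$, and has singular part $\frac{dx\,dx'}{2(x-x')^2}$ on the diagonal.

Write $\omega_{g,n}=W_g(p_1,\dots,p_n)\,dx_1\cdots dx_n$, where $g\in\frac12\mathbb Z_{\ge0}$. Its *level* is $2g-2+n$, and it is *stable* if the level is positive. The initial data are
$$W_0(p)=y,\qquad \omega_{0,2}=K,\qquad W_{1/2}(p)=-\frac{Qy'}{2y}+\frac{\theta}{dx}.$$
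Put $W_0^\circ(p,p')=W_0(p,p')-\frac1{2(x-x')^2}$, and $W^\circ=W$ in all other cases. For $I=\{z_1,\dots,z_n\}$ define
$$P_g(p;I)=\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}W_{g_1}(p,I_1)W_{g_2}(p,I_2)+W^\circ_{g-1}(p,p,I)+Q\,\partial_xW_{g-\frac12}(p,I).\tag{1}$$
Under Möbius changes of coordinate, $P_g\,dx^2$ is a quadratic differential. We often omit the factors $dx$. For $(g,I)\ne(0,\emptyset)$ write $P_g=2yW_g(p,I)+\mathrm{Rec}_g(p;I)$, so that Rec involves only lower levels.

A **generalized cycle** $\ell$ is a linear combination of the following functionals of $\xi$:

1. a period of $\xi^-$;
2. $\int_{\sigma s}^s\xi^-$, for $s\in S\setminus R$;
3. $\operatorname{Res}_b(2vy\,\xi^-)$, where $b$ is a pole of $\varphi$ of order at least 3 and $v\partial_x$ is a local holomorphic vector field vanishing at $b$.

Let $\delta$ be a first-order deformation of $\varphi$ that fixes $X$ and the positions and orders of the poles. We take it at fixed $x$, holding fixed $\mathcal A$ and the residues and $\mathcal A$-periods of $\theta$. Then $\delta\lambda=\ell K$ for some $\ell$, since types 2 and 3 produce all possible principal parts and type 1 produces all odd holomorphic differentials.

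### 1.3 Results

**Theorem A.** *There is a unique family of stable meromorphic multidifferentials $\omega_{g,n}$, $n\geq1$, such that:*

- *(a) $\omega_{g,n}$ is symmetric and residue-free, with poles only on $p_i\in R^*$ and $p_i=\sigma p_j$;*
- *(b) for generic $I$, $P_g(\cdot\,;I)$ is $\sigma$-invariant and $D$-regular at the branch points;*
- *(c) the $\mathcal A$-periods of $\omega_{g,n}$ vanish.*

*Their periods along $\sigma$-invariant cycles also vanish. If $\Phi$ is a local primitive of $\lambda$, then*
$$(2-2g-n)\,\omega_{g,n}(I)=\sum_{R^*\cup\sigma I}\operatorname{Res}\Phi\,\omega_{g,n+1}(\cdot,I).\tag{2}$$
*For $g>1$ put $F_g=\frac1{2-2g}\sum_{R^*}\operatorname{Res}\Phi\,\omega_{g,1}$. If $\delta\lambda=\ell K$, then*
$$\delta\omega_{g,n}=\ell\,\omega_{g,n+1}\quad(g\geq0,\ n\ge1),\qquad \delta F_g=\ell\,\omega_{g,1}\quad(g>1).\tag{3}$$
*If $X=\mathbb P^1$ and $\infty$ is a pole, the $\omega_{g,n}$ are the output of the recursion of [KO1, O1].*

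The nine **hypergeometric** curves are exactly those with $X=\mathbb P^1$ and $\deg D=3$. For these, put
$$\hat\varphi=\varphi+\hbar P_{1/2}(\cdot\,;\emptyset)+\hbar^2P_1(\cdot\,;\emptyset).$$
At a point $s$ over a pole of even order, put $\hat m=m+\hbar\nu=\operatorname{Res}_s(\lambda+\hbar\theta)$. We use the Virasoro parameters
$$c=1-6Q^2,\qquad \Delta(\hat m)=\hbar^{-2}\big(\hat m^2-\epsilon^2/4\big).$$
We shall see that $\hat\varphi$ has leading coefficient $\hbar^2\Delta(\hat m)$ at a double pole.

Take finitely many hypergeometric pieces $(\varphi_v,\theta_v)$. Pair some of their double poles into edges $e=\{h,h'\}$, forming a connected graph. At each paired pole $h$ choose a centred Möbius coordinate $x_h$ and a preimage $s_h$, and assume $\hat m_{h'}=-\hat m_h$. The plumbing $x_hx_{h'}=q_e$ gives a surface $X_q$.

Attach to $h$ the Verma module of weight $\Delta_e=\Delta(\hat m_h)$ over $\mathbb C((\hbar))$, with $T_h(x_h)=\sum L_nx_h^{-n-2}$. Let $\rho_v$ be the linear form on the tensor product of the modules at $v$ that equals 1 on the highest-weight vector and satisfies the Ward identity:

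> **(W)** For every vector $f$, the series $\rho_v(T_h(x_h)f)\,dx_h^2$ are the expansions of one rational quadratic differential. Its difference from $\hbar^{-2}\rho_v(f)\hat\varphi_v$ is $D$-regular away from the paired poles.

For three double poles, $\rho_v$ is the usual three-point block. For the Kummer and Bessel pieces, it is the pairing with Gaiotto's Whittaker vector [G]. Let $\Theta_{e,k}$ be the inverse Shapovalov form at level $k$. The **conformal block** is
$$Z(q)=\Big(\bigotimes_v\rho_v\Big)\Big(\bigotimes_e\sum_{k\ge0}q_e^k\,\Theta_{e,k}\Big).$$
The Virasoro block of any pants decomposition of any punctured surface has this form.

For small $q$, let $\varphi_q$ be the deformation on $X_q$ for which $\lambda$ keeps its principal parts at the unpaired poles and its periods $2\pi i\,m_h$ around the necks. Define $\theta_q$ likewise, and let $\mathcal A$ be spanned by the odd lifts of the neck cycles. Put
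$$H_{e,g}(q)=\frac1{2\pi i}\oint x_hP_g(x_h;\emptyset)\,dx_h .$$

**Theorem B (main theorem).** *The functions $H_{e,g}$, and the free energies $F_g(\varphi_q)$ for $g>1$, are holomorphic at $q=0$. Moreover*
$$\Delta_e+q_e\partial_{q_e}\log Z=\sum_{g\ge0}\hbar^{2g-2}H_{e,g},\tag{4}$$
$$F_g(\varphi_q)=\sum_vF_g(\varphi_v)+[\hbar^{2g-2}]\log Z(q)\qquad(g>1).\tag{5}$$
*In particular, every ħ-coefficient of $\log Z$ converges near $q=0$.*

To evaluate the constants in (5), write $Q=\beta^{1/2}-\beta^{-1/2}$, $\epsilon_1=\hbar\beta^{1/2}$ and $\epsilon_2=-\hbar\beta^{-1/2}$. Put
$$\Psi(m)=-\big[4\sinh(\epsilon_1\partial_m/2)\sinh(\epsilon_2\partial_m/2)\big]^{-1}\log m .$$
For $g>1$, its coefficients are given by double Bernoulli polynomials:
$$\Psi_g(m+\hbar\nu):=[\hbar^{2g-2}]\Psi(m+\hbar\nu)=\frac{(-1)^{2g}B_{2,2g}(\frac Q2+\nu\mid\beta^{1/2},-\beta^{-1/2})}{2g(2g-1)(2g-2)\,m^{2g-2}}.$$
This is even in $\hat m$. Put $\Psi_g^\sharp(\hat m)=\Psi_g(\hat m+\epsilon/2)+\Psi_g(\hat m-\epsilon/2)$.

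**Theorem C.** *For $g>1$, the hypergeometric curves with a double pole have the following free energies.*

| Curve (pole orders) | $F_g$ |
|---|---|
| Gauss (2,2,2) | $\sum_{\pm,\pm}\Psi_g(\hat m_0\pm\hat m_1\pm\hat m_\infty)-\frac12\sum_i\Psi_g^\sharp(2\hat m_i)$ |
| Degenerate Gauss (1,2,2) | $\sum_\pm\Psi^\sharp_g(\hat m_1\pm\hat m_\infty)-\frac12\Psi_g^\sharp(2\hat m_1)-\frac12\Psi_g^\sharp(2\hat m_\infty)$ |
| Legendre (1,1,2) | $\Psi_g(\hat m+\epsilon)+2\Psi_g(\hat m)+\Psi_g(\hat m-\epsilon)-\frac12\Psi_g^\sharp(2\hat m)$ |
| Kummer (2,4) | $\sum_\pm\Psi_g(\hat m_0\pm\hat m_\infty)-\frac12\Psi_g^\sharp(2\hat m_0)$ |
| Bessel (2,3) | $-\frac12\Psi_g^\sharp(2\hat m_0)$ |

With $\nu=Q\mu/2$, these are the five remaining cases of the conjecture of [KO2].

**Example: pure SU(2).** Glue two Bessel pieces $(x+a^2)dx^2/x^2$, with $\theta=0$. The result is the Seiberg–Witten differential $(x^{-1}+ux^{-2}+qx^{-3})dx^2$, and $Z$ is the norm of the Whittaker vector. By [HJS], this norm is Nekrasov's instanton function with Coulomb parameters $\pm a$ and $\Lambda^4=q$. So for all $\beta$ and all $g>1$,
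$$F_g=-\Psi_g^\sharp(2a)+[\hbar^{2g-2}]\log Z^{\rm inst}(a,\epsilon_1,\epsilon_2;q).$$

## 2. Existence

### 2.1 Two lemmas

**Lemma 1.** *Let $\xi$ be a meromorphic differential with $\lambda\xi$ invariant under $\sigma$. Suppose that for each $b\in X$, either $\lambda\xi$ is $D$-regular at $b$, or $\xi$ is holomorphic at some preimage of $b$. Then $\xi$ is odd and holomorphic. If its $\mathcal A$-periods vanish, then $\xi=0$.*

*Proof.* The differential is odd, so it is holomorphic on every fibre. An odd holomorphic differential is determined by its $\mathcal A$-periods. ∎

Applied to the difference of two solutions at the lowest level where they differ, this gives the uniqueness in Theorem A.

**Lemma 2.** *Let $w(p,p')$ be a meromorphic bidifferential. Suppose that, after removing finitely many points of $\Sigma$, its only pole is on $p'=\sigma p$, with no residue in either variable. Then $\kappa(w)=\operatorname{Res}_{p'=\sigma p}\int^pw$ is a constant. For chains $\Gamma,\Gamma'$ in general position, the two iterated integrals of $w$ differ by $2\pi i\,\kappa(w)\,(\Gamma\cdot\sigma\Gamma')$, up to a universal sign.*

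*Proof.* The local primitive $\int^pw$ is meromorphic. The derivative in $p$ of its residue is the residue of $w$, which is zero. So $\kappa$ is constant, and locally
$$w=\kappa\,\frac{dx\,dx'}{(x-x')^2}+d\,d'f$$
with $f$ meromorphic. On two short crossing arcs, both iterated integrals of $dd'f$ equal the alternating sum of $f$ at the four corners. Those of the first term differ by $\pm2\pi i\kappa$. Now subdivide the chains. ∎

### 2.2 Local identities

Attach to each $z_j$ a variable $t_j$ with $t_j^2=0$. Put $\mathbf W_{p\dots}=\sum\hbar^{2g}t^IW_g(p,\dots,I)$, and define $\mathbf P(p;\dots)$ likewise. Write $\partial=\partial_x$ and $\partial'=\partial_{x'}$. Then (1) reads
$$\mathbf P(p)=\mathbf W_p^2+\hbar^2\mathbf W^\circ_{pp}+\epsilon\,\partial\mathbf W_p,\tag{6}$$
and adding an argument acts on this identity as a derivation. Only $K$ is singular on the diagonal. Hence, near $p=p'$,
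$$\mathbf P(p;p')=\partial'\frac{\mathbf W_{p'}}{x-x'}-\frac{\epsilon}{(x-x')^3}+\text{regular}.\tag{7}$$

Define
$$\mathbf U(p,p')=2\mathbf W_p\,\mathbf P(p';p)+\hbar^2\mathbf P(p';p,p)+\epsilon\,\partial\mathbf P(p';p).\tag{8}$$
Expanding gives
$$\begin{aligned}\mathbf U={}&4\mathbf W_p\mathbf W_{p'}\mathbf W_{pp'}+2\hbar^2\big(\mathbf W_p\mathbf W_{pp'p'}+\mathbf W_{p'}\mathbf W_{ppp'}+\mathbf W_{pp'}^2\big)+\hbar^4\mathbf W_{ppp'p'}\\&+2\epsilon\big(\mathbf W_p\partial'+\mathbf W_{p'}\partial\big)\mathbf W_{pp'}+\epsilon\hbar^2\big(\partial'\mathbf W_{ppp'}+\partial\mathbf W_{pp'p'}\big)+\epsilon^2\partial\partial'\mathbf W_{pp'}.\end{aligned}\tag{9}$$
This expression is symmetric in $p$ and $p'$. Its singular terms on the diagonal are
$$\frac{c\hbar^2}{2(x-x')^4}+\frac{2}{(x-x')^2}\Big[\mathbf W_p\mathbf W_{p'}+\hbar^2\mathbf W^\circ_{pp'}+\epsilon\frac{\mathbf W_p-\mathbf W_{p'}}{x-x'}\Big].$$
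The bracket is symmetric and equals $\mathbf P$ on the diagonal. Therefore
$$\mathbf U=\frac{c\hbar^2}{2(x-x')^4}+\frac{\mathbf P(p)+\mathbf P(p')}{(x-x')^2}+\text{regular}.\tag{10}$$

### 2.3 The induction

We first construct a family satisfying (b), (c) and the weaker condition

> (a′) $\omega_{g,n}$ is symmetric, has poles only on $p_i\in R$ and $p_i=\sigma p_j$, and has no residue on $p_i=\sigma p_j$.

An odd differential has no residue on $R$, so (c) makes sense. Note that $P_{1/2}(\cdot\,;\emptyset)=2\lambda\theta$ and $P_0(\cdot\,;z)=2\lambda K$ satisfy (b). Assume that all lower levels have been constructed.

**Step 1: solving in the first variable.** Put $\varrho=\mathrm{Rec}_g(\cdot\,;I)/2\lambda$.

At $s\in S\setminus R$, Rec has at most a simple pole unless $(g,I)=(1,\emptyset)$. In that case it has at most a double pole. Over a double pole of $\varphi$, the leading coefficient is then $\nu^2-Q^2/4$ on both sheets. So $\varrho$ is holomorphic on $S\setminus R$, except for simple poles with opposite residues in this one case.

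Consequently there is an odd differential $\chi$ with the same principal parts as $\varrho$ on $I\cup(S\setminus R)$, and with no other poles except on $\sigma I$. For $I\ne\emptyset$ we may take
$$\chi(p)=\sum_j\operatorname{Res}_{p'=z_j}\eta^{p'}(p)\,\varrho(p'),\qquad \eta^{p'}(p)=2\int_{r_0}^{p'}K(p,\cdot),\quad r_0\in R.\tag{11}$$
Define $\omega(p;I)=\chi-\varrho+(\text{odd holomorphic})$, choosing the last term so that the periods vanish on fixed representatives of $\mathcal A$. Then (b) holds, and the poles in $p$ lie in $R\cup\sigma I$.

The result is symmetric in $I$. It is meromorphic in $I$ away from the chosen cycles. There it is holomorphic whenever $z_j\notin R$ and $z_i\neq\sigma z_j$, for generic $p$, because the residues at colliding points $z_j$ can be enclosed in one fixed contour.

If $I=\emptyset$, the inductive step is complete. Otherwise rename the arguments $(p;p',I)$ and call the new coefficient $w(p,p')$. We must prove that it is symmetric. Put
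$$V(p,p')=2y(p')\,w(p,p')+\mathrm{Rec}_g(p';p,I).$$
This has zero $\mathcal A$-periods in $p$. We shall show that it satisfies (b) in $p'$.

Let $U$ be the coefficient of $\hbar^{2g}t^I$ in (9), with $w(p,p')$ inserted in the single term of the current level. Reading (8) in both orders gives
$$U=2y(p)V(p,p')+M(p,p')=2y(p')P_g(p;p',I)+M(p',p).\tag{12}$$
Here $M(p,p')$ is linear in lower-level expressions $P_h(p';\dots)$, so it satisfies (b) in $p'$. By the second equality, **$U$ satisfies (b) in $p$**. It also satisfies (10).

**Step 2: invariance in $p'$.** Put $\xi(p)=V(p,p')-V(p,\sigma p')$. By (12),
$$2y\,\xi=U(p,p')-U(\sigma p,\sigma p'),$$
and this satisfies (b) in $p$. By (10) and the invariance of $P_g(\cdot\,;I)$, it is regular at $p=p'$. Lemma 1 gives $\xi=0$.

**Step 3: the residue at $p=\sigma p'$.** By induction, $\mathrm{Rec}_g(p';p,I)$ has no residue at $p=p'$ or $p=\sigma p'$. Since $w$ is regular at $p=p'$, the differential $V(\cdot,p')$ has no residue there. Replacing $p'$ by $\sigma p'$ and using Step 2, it has none at $\sigma p'$ either. Hence $w$ has no residue at $p=\sigma p'$.

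The same holds for each $z_j$. So $\omega$ is independent of the representatives of $\mathcal A$, and is globally meromorphic in all variables.

**Step 4: regularity in $p'$ at a branch point $b$.** Centre $x$ at $b$ and put $d=d_b$. For $j\ge d$, let $\xi_j(p)=\operatorname{Res}_{x'=0}x'^jV(p,p')\,dx'$. By (12),
$$2y\,\xi_j=\operatorname{Res}_{x'=0}x'^j\,U\,dx'.$$
This is invariant in $p$ and $D$-regular at the other branch points.

To treat $b$ itself, note that $U$ now descends to $X\times X$. Let $U^{\rm sing}$ be its singular part as displayed in (10). Since $(g,I)\neq(0,\emptyset)$, the inductive hypothesis shows that $U^{\rm sing}$ has pole order at most $d$ along $x=0$ and along $x'=0$. It therefore does not contribute to the residue. The remainder $U-U^{\rm sing}$ has no diagonal pole, so it equals $x^{-d}x'^{-N}$ times a holomorphic function, for some $N$.

Thus $2y\xi_j$ is $D$-regular at $b$ too. Lemma 1 gives $\xi_j=0$ for all $j\geq d$, so $V$ satisfies (b) in $p'$.

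**Step 5: symmetry.** By Steps 1, 2 and 4 and Lemma 1, the difference $w(p,p')-w(p',p)$ is odd and holomorphic in $p'$. By antisymmetry, the same holds in $p$. Since $\mathcal A$ is isotropic, Lemma 2 lets us compute $\mathcal A\times\mathcal A$ periods in either order. They all vanish, so the difference is zero. This completes the induction.

**Lemma 3.** *Let $r\in R\cap S$, with local coordinate $\zeta=\sqrt x$. Rescale a nonempty set of arguments by $\zeta_i\mapsto t\zeta_i$, differentials included. Then every stable $\omega_{g,n}$ is $O(t)$ at generic arguments. In particular, it has no pole on $p_i=r$.*

*Proof.* Use induction on the level. The forms $K$, $W_0^\circ dx\,dx'$ and $W_{1/2}dx$ are $O(1)$, while $1/\lambda=O(t)$. Derivatives $dx\,\partial_x$ and restrictions to diagonals preserve such estimates. So $\varrho(p)=O(1)$ always, and $\varrho(p)=O(t)$ if $p$ is rescaled.

By symmetry we may assume that $p$ is rescaled. Consider a term of (11). If $z_j$ is rescaled, rescale its contour too; then $\eta=O(1)$ and $\varrho=O(t)$. Otherwise $\eta=O(t)$ and $\varrho=O(1)$. Finally, the periods to be subtracted are $O(1)$, and holomorphic differentials are $O(t)$. ∎

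We record a consequence of Step 1 and (b).

> **(R)** At the poles of $\varphi$, every $P_g(\cdot\,;I)$ is $D$-regular, except possibly $P_0(\cdot\,;\emptyset)=\varphi$, $P_{1/2}(\cdot\,;\emptyset)=2\lambda\theta$ and $P_1(\cdot\,;\emptyset)$. The last can fail only at double poles, where its leading coefficient is $\nu^2-Q^2/4$.

## 3. Variations and the end of the proof of Theorem A

Under $\lambda\mapsto t\lambda$, the form $\omega_{g,n}$ scales by $t^{2-2g-n}$. Fix a generalized cycle $\ell_0$ with $\ell_0K=\lambda$.

**Proposition 4.** *The constant $\kappa$ vanishes for every stable $\omega_{g,n}$, and $\delta\omega_{g,n}=\ell\omega_{g,n+1}$ for all $n\geq1$.*

*Proof.* Suppose first that $n\ge3$. Apply $\kappa$, in the variables $p,p'$, to $P_g(z;p,p',I)$. Terms with $p$ and $p'$ in different factors are killed. By induction only $2y(z)\,\kappa(W_g(z,\cdot,\cdot,I))$ survives. It satisfies (b) in $z$, so it vanishes by Lemma 1.

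Put $\kappa_g=\kappa(\omega_{g,2})$ for $g>0$. By Lemma 2, the $\mathcal A$-periods of $\ell\omega_{g,n+1}$ vanish for $n\geq2$. For $n=1$ and $g>0$, they are $\kappa_g$ times constants independent of $g$. Let $\delta^\flat$ be the deformation for which $\delta^\flat\lambda$ is holomorphic with these constants as periods. Put
$$\hat\delta=\delta+\sum_{g>0}\hbar^{2g}\kappa_g\,\delta^\flat,\qquad \Xi_{p\dots}=\ell\,\mathbf W_{p\dots\bullet}-\hat\delta\,\mathbf W_{p\dots}.$$
All $\mathcal A$-periods of $\Xi_p$ vanish, and (6) gives
$$2\mathbf W_p\Xi_p+\hbar^2\Xi_{pp}+\epsilon\,\partial\Xi_p=\ell\,\mathbf P(p;\bullet)-\hat\delta\,\mathbf P(p).\tag{13}$$
The right side is invariant, and it is $D$-regular at the zeros and simple poles of $\varphi$.

We claim that it is also $D$-regular at every other pole $b$. Centre $x$ at $b$, put $d=d_b$, and let $G=(x'/x)^d/(x-x')$. By (7) and (R),
$$\mathbf P(x;p')=\partial'\big(G\,\mathbf W_{p'}-\tfrac\epsilon2\,\partial'G\big)+x^{-d}C(x,p'),\tag{14}$$
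where $C\,dx'$ is jointly holomorphic for $x$ near $0$ and $p'$ near the fibre over $b$.

Work modulo $O(x^{-d})$. The functional $\ell$ kills terms invariant in $p'$. A holomorphic coefficient of $\mathbf W_{p'}dx'$ gives no boundary term, because $G$ vanishes at $x'=0$. It gives no residue, because $x'^d(vy)'W^-dx'$ is holomorphic. This leaves $y$ and $\theta$:

- The contribution of $y$ is $2\lambda\,\ell K=\delta\varphi$.
- For a path, $\theta\sim\nu\,dx/x$ contributes $2\nu/x^2$, while $\delta\lambda\sim dx/x$. For a residue it contributes $-2\nu(vy)'/x$, while $\delta\lambda+d(vy)$ is holomorphic. In both cases the contribution is $2\theta\,\delta\lambda\equiv\delta(2\lambda\theta)$.

By (R), the remaining terms of $\hat\delta\mathbf P$ are $D$-regular. This proves the claim.

The coefficients of $\Xi_p$ are holomorphic at $p=z_j$. Applying Lemma 1 to (13), level by level, gives $\Xi=0$.

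Suppose that $g$ is minimal such that $\kappa_g$ is not identically zero as a function of $\varphi$. Apply $\kappa$ to the coefficient of $\hbar^{2g}t^{\emptyset}$ in $\Xi_{pp'}=0$. Since $\kappa(\omega_{g,3})=0$ and the singular part of $K$ is fixed, we obtain $\delta\kappa_g=0$ for every $\delta$. But $\kappa_g$ is homogeneous of degree $-2g\neq0$, a contradiction. Hence all $\kappa_g$ vanish and $\hat\delta=\delta$. ∎

**Invariant periods.** Let $\Gamma$ be an invariant cycle avoiding $R$. Then $\oint_\Gamma K=0$. Integrate $P_g(z;p,I)$ over $p\in\Gamma$. Induction and Lemmas 1 and 2 give $\oint_\Gamma\omega_{g,n}=0$ for $n\ge2$. For $n=1$ and $g\geq1$,
$$(1-2g)\oint_\Gamma\omega_{g,1}=\oint_\Gamma\ell_0\,\omega_{g,2}=\ell_0\oint_\Gamma\omega_{g,2}=0 .$$
Taking $\Gamma$ to be a small loop around a point of $R$ completes the proof of (a).

**The dilaton equation.** Let $\xi$ be residue-free and holomorphic on $S$, with zero $\mathcal A$-periods. Comparing principal parts and periods gives the first identity below, and applying $\ell$ gives the second:
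$$\xi^-(p)=\sum\operatorname{Res}_{p'}\Big(\int^{p'}K(p,\cdot)\Big)\xi(p'),\qquad \ell\xi=\sum\operatorname{Res}\Big(\int\ell K\Big)\xi.\tag{15}$$
The sums run over the poles of $\xi$. Taking $\ell=\ell_0$ and $\xi=\omega_{g,n+1}(\cdot,I)$ proves (2).

**Lemma 5.** *Let $g>1$. Consider a holomorphic family, in which $X$ may vary, such that $\delta W_h(p)=\oint v\,P_h(x;p)\,dx$ for $h=0,g$ and $p$ near $R^*$. Then $\delta F_g=\oint v\,P_g(x;\emptyset)\,dx$.*

*Proof.* Put $\mathcal D=\sum_{R^*}\operatorname{Res}\Phi$. Homogeneity, Proposition 4 and (15) give
$$(2-2g)P_g(x;\emptyset)=\ell_0P_g(x;\cdot)=\mathcal DP_g(x;\cdot)+2yW_g^-.$$
The last term is the sum of the residues at the two points above $x$, computed from (7). On the other hand,
$$(2-2g)\,\delta F_g=\mathcal D\,\delta\omega_{g,1}+\sum_{R^*}\operatorname{Res}\,\delta\Phi\;\omega_{g,1}.$$
The first term is $\oint v\,\mathcal DP_g$. Since $P_0(x;p)=2yK$, the second is $\oint 2vyW_g^-$ by (15). ∎

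**Variation of $F_g$.** Suppose $\ell$ has type 3. For $g>1$ we have $\mathrm{Rec}_g=o(x^{-2})$ at the pole, by Step 1 and Lemma 3. So $\ell\omega_{g,n+1}=\operatorname{Res}vP_g\,dx$, and Lemma 5 applies.

Suppose $\ell$ has type 1 or 2. By (15),
$$(2-2g)\,\delta F_g=\ell\omega_{g,1}+\ell_0\ell\,\omega_{g,2}.$$
Since $\ell\ell_0\omega_{g,2}=(1-2g)\ell\omega_{g,1}$, it suffices to commute $\ell$ with each summand of $\ell_0$. By Lemma 2, the only case to check is a path $\ell$ and a summand attached to the same pole.

A path to that pole differs from $\pm\ell$ by a closed cycle. For a residue at that pole, we may replace $2yW_g^-$ by $P_g(x;p')$ in either order, because Rec and $\ell\,\mathrm{Rec}$ have at most simple poles. The two operations commute on the last term of (14). The first term gives zero in both orders, since $G$ and $\operatorname{Res}_{x=0}vG\,dx$ both vanish at $x'=0$. This proves (3).

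**Comparison with [KO1, O1].** These papers use $W_0^\circ$ as $\omega_{0,2}$, and their parameters $\mu_p,\kappa_i$ specify $\theta$. Their Rec differs from ours only by $\frac12(x-x_1)^{-2}(x-x_2)^{-2}$ for $\omega_{0,3}$ and by $Q(x-x_1)^{-3}$ for $\omega_{1/2,2}$, up to sign. Both terms satisfy (b). Their recursion is
$$\omega_{g,n+1}(p_0,I)=\frac1{2\pi i}\Big(\oint_{C_+}-\oint_{C_-}\Big)\frac{\eta^p(p_0)}{4\lambda(p)}\,\mathrm{Rec}_g(p;I).$$
Here $C_+$ encloses $p_0$, $I$ and one point of each pair in $S\setminus R$, while $C_-$ encloses their $\sigma$-images and $R$.

Substitute our solution, $\mathrm{Rec}=P-2\lambda\omega$. The form $\eta^pP/\lambda$ is invariant in $p$ and holomorphic on $R$, so its contributions cancel. For $\eta^p\omega$, the Riemann bilinear identity and (c) give $\oint_{C_-}=-\oint_{C_+}$. Its only pole inside $C_+$ is $p_0$, with residue $-\omega(p_0,I)$. So our solution satisfies their recursion, and Theorem A is proved. ∎

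## 4. Proof of Theorem B

### 4.1 The pieces

For each paired pole $h$, consider the Fock space $\mathbb C((\hbar))[u_{h,1},u_{h,2},\dots]$. For $k>0$ put
$$J_{-k}=u_{h,k},\qquad J_0=\hat m_h+\frac\epsilon2,\qquad J_k=\frac{\hbar^2k}2\,\frac{\partial}{\partial u_{h,k}}.$$
With $J=\sum J_kx_h^{-k-1}$, the free-field formula $\hbar^2T={:}J^2{:}+\epsilon J'$ defines a Virasoro action of central charge $c$. The vector $1$ has highest weight $\Delta(\hat m_h)$, and for $n\neq0$,
$$\hbar^2L_n=\sum_{k\ne0,n}J_kJ_{n-k}+(2\hat m_h-n\epsilon)J_n.\tag{16}$$
Modulo ħ, the operator $\hbar^2L_{-n}$ is multiplication by $2m_hu_{h,n}$ plus a polynomial in earlier variables. Since $m_h\neq0$, this Fock space is the Verma module.

Introduce formal variables $\tau_{h,k}$ and the functional
$$\tau=\sum_{h,k}\frac{\tau_{h,k}}{2\pi i}\oint x_h^{-k}(\cdot),$$
using circles on the sheet of $s_h$. Repeated integrations use slightly different radii. Define a linear form $\langle\cdot\rangle$ on polynomials in $u$ by
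$$\big\langle e^{\tau\cdot u/\hbar^2}\big\rangle=e^{\mathcal G/\hbar^2},\qquad \mathcal G=\sum_{g\geq0,\,n\ge1}\frac{\hbar^{2g}}{n!}\,\tau^{\otimes n}\omega_{g,n}.\tag{17}$$
The singular part of $K$ contributes nothing to $\mathcal G$, because
$$\oint\frac{x'^{-k}\,dx'}{(x-x')^2}=0\quad\text{for $k\geq1$ and $x$ inside the circle}.\tag{18}$$
Let $\mathbf W^\tau$ and $\mathbf P^\tau$ be the series obtained by applying $\tau^{\otimes n}/n!$ to the arguments $I$ and summing. They satisfy (6).

**Proposition 6.** *On a hypergeometric piece, (W) has a unique normalized solution, namely $\langle\cdot\rangle$.*

*Proof.* Since $\deg D=3$, for each $h$ and $n\ge1$ there is a vector field $(x_h^{1-n}+\cdots)\partial_{x_h}$ that is holomorphic away from $h$ and vanishes on $D-[h]$. Pair it with (W) and apply the residue theorem. This expresses $\rho_v(L_{-n}f)$ through vectors of lower level, which proves uniqueness.

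For existence, take $p$ near $s_h$ and outside the circles, and write $x=x_h$. Then
$$\mathbf W^\tau_p=\frac{J_0}x+\sum_k\frac{\partial\mathcal G}{\partial\tau_{h,k}}x^{k-1}+\sum_k\frac k2\tau_{h,k}x^{-k-1},\qquad \mathbf W^{\tau\circ}_{pp}=\sum_{k,l}\frac{\partial^2\mathcal G}{\partial\tau_{h,k}\partial\tau_{h,l}}x^{k+l-2}.$$
The last sum in $\mathbf W_p^\tau$ comes from the singular part of $K$. By (6),
$$\hbar^2\big\langle T_h(x)\,e^{\tau\cdot u/\hbar^2}\big\rangle=e^{\mathcal G/\hbar^2}\,\mathbf P^\tau(x).$$
The right side is a global quadratic differential, independent of $h$. By (R), it has the poles required in (W). ∎

### 4.2 Holomorphy at $q=0$

Choose $r$ so that the discs $|x_h|\le3r$ are disjoint and contain no other zeros or poles. Let $Y$ be the complement of the discs $|x_h|<r$. It embeds in $X_q$ for all small $q$, including the nodal curve $X_0$. Let $E$ be the number of edges, and let $D$ now be supported on the unpaired poles.

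A section of $\omega_{X_0}^{\otimes2}(D)$ consists of quadratic differentials on the pieces, with at most double poles at the nodes and matching leading coefficients. Each piece has $\deg D_v=3$, so these $E$ coefficients are free and determine the section. Riemann–Roch gives Euler characteristic $E$, and hence $H^1=0$.

By cohomology and base change, $H^0(\omega_{X_q}^{\otimes2}(D))$ has a basis $\phi_e(q)$ holomorphic at $q=0$. Likewise, any holomorphic family of principal parts in $Y$ is realized by a holomorphic family of differentials. At $q=0$, the neck periods of the $\phi_e/\lambda$ form an invertible matrix, because $m_h\ne0$.

The implicit function theorem now produces $\varphi_q$. On a neck it is a nonvanishing function times $(dx_h/x_h)^2$. So the cover splits there, and the sheet of $s_h$ joins that of $s_{h'}$.

Every other $P_g(\cdot\,;I)$ is the unique solution of a linear problem:

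- its principal parts modulo $D$ are prescribed by (7) and (R);
- the $\mathcal A$-periods of $(P_g-\mathrm{Rec}_g)/2\lambda$ are prescribed.

This problem involves only lower-level correlators at points over $Y$, and it remains nondegenerate at $q=0$. By induction, all correlators over $Y$ are holomorphic at $q=0$. Cauchy's formula extends this conclusion to coinciding arguments.

At $q=0$ the problem is solved by the correlators of the pieces, taken to be zero when the arguments lie on different pieces. Their leading coefficients at the nodes match by (R). Writing $\langle\cdot\rangle_q$ for (17) on $X_q$, with circles of radius about $2r$, we obtain
$$F_g(\varphi_q)\big|_{q=0}=\sum_vF_g(\varphi_v),\qquad \langle\cdot\rangle_0=\bigotimes_v\rho_v.\tag{19}$$

### 4.3 Variation of the plumbing parameter

Fix $e=\{h,h'\}$, put $x=x_h$, and cut $X_q$ along $|x|=r$. Let $\delta=q_e\partial_{q_e}$, taken at fixed $x_h$ outside the cut and at fixed $x_{h'}$ inside it. We claim that
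$$\delta W_g(I)=\frac1{2\pi i}\oint_{|x|=r}x\,P_g(x;I)\,dx\qquad(I\ne\emptyset).\tag{20}$$

Let $\Xi$ be the generating series of the left side minus the right side. When an argument $p$ crosses the cut inwards, the left side jumps by $\partial(xW_g)$, because $x=q_e/x_{h'}$. By (7), the right side jumps by the same amount. So $\Xi_p$ is globally meromorphic.

It is holomorphic away from $R\cup\sigma I$ and has zero $\mathcal A$-periods. By (6) and (8),
$$2\mathbf W_p\Xi_p+\hbar^2\Xi_{pp}+\epsilon\,\partial\Xi_p=\delta\mathbf P(p)-\frac1{2\pi i}\oint x'\,\mathbf U(p,p')\,dx'.$$
The right side satisfies (b) in $p$. Lemma 1 and induction give $\Xi=0$, proving (20). Lemma 5 now yields
$$q_e\partial_{q_e}F_g=H_{e,g}\qquad(g>1).\tag{21}$$

### 4.4 The sewing equation

Take $p$ on $|x|=r$, on the sheet of $s_h$. By (18), the singular part of $K$ does not contribute to $\mathbf W_p^\tau$. The kernel $K$ and all stable correlators have zero period on this circle, because both their odd and their invariant periods vanish. Hence
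$$\mathbf W^\tau_p=\frac{J_0}x+\mathcal J\mathcal G,\qquad \mathbf W^{\tau\circ}_{pp}=\mathcal J^2\mathcal G,\qquad \mathcal J=\sum_{k\ge1}\Big(x^{k-1}\frac\partial{\partial\tau_{h,k}}-q_e^kx^{-k-1}\frac\partial{\partial\tau_{h',k}}\Big).$$
Put $N_e=-2\sum_kq_e^k\,u_{h,k}u_{h',k}$. Substituting in (6) gives
$$\frac1{2\pi i}\oint x\,\mathbf P^\tau dx=\hbar^2\Delta_e+\frac{\langle N_e\,e^{\tau\cdot u/\hbar^2}\rangle_q}{\langle e^{\tau\cdot u/\hbar^2}\rangle_q}.\tag{22}$$
By Cauchy's estimates, the sum over $k$ converges uniformly near $q=0$ in each order of ħ and $\tau$.

By (20), $\delta\mathcal G$ equals (22) minus its value at $\tau=0$. Therefore, for every polynomial $f$,
$$\hbar^2q_e\partial_{q_e}\langle f\rangle_q=\langle N_ef\rangle_q-\langle N_e\rangle_q\langle f\rangle_q .$$
Since $N_e=O(q_e)$, these equations determine the Taylor series of $\langle\cdot\rangle_q$ from $\langle\cdot\rangle_0$. Their solution in $\mathbb C((\hbar))[[q]]$ is
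$$\langle f\rangle_q=\frac{\langle f\,\Theta_q\rangle_0}{\langle\Theta_q\rangle_0},\qquad \Theta_q=\exp\Big(-\frac2{\hbar^2}\sum_{e,k}\frac{q_e^k}k\,u_{h,k}u_{h',k}\Big).$$

At $q=1$ we have $(J_k^{(h)}+J_{-k}^{(h')})\Theta_1=0$ for $k\ne0$. Since $\hat m_{h'}=-\hat m_h$, formula (16) gives $L_n^{(h)}\Theta_1=L_{-n}^{(h')}\Theta_1$. Together with the constant term 1, this characterizes the inverse Shapovalov form. So $\langle\Theta_q\rangle_0=Z(q)$ by (19), and
$$\langle N_e\rangle_q=\hbar^2q_e\partial_{q_e}\log Z.$$
Setting $\tau=0$ in (22) proves (4). Equations (19) and (21) then give (5). ∎

## 5. Proof of Theorem C

### 5.1 The Gauss curve

Let
$$\varphi=\Big(\frac{m_0^2}{x^2}+\frac{m_1^2}{(x-1)^2}+\frac{m_\infty^2-m_0^2-m_1^2}{x(x-1)}\Big)dx^2,$$
with $m_i\neq0$ and $m_0\pm m_1\pm m_\infty\neq0$. Choose $s_0,s_1,s_\infty$ so that $y+\hbar\theta/dx$ behaves there as $\hat m_0/x$, $\hat m_1/(x-1)$ and $\hat m_\infty/x$. The sign convention at infinity does not affect Theorem C. Put
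$$\Lambda=\Psi'(\hat m_\infty+\hat m_1+\hat m_0)+\Psi'(\hat m_\infty+\hat m_1-\hat m_0)-\Psi'(2\hat m_1+\tfrac\epsilon2)-\Psi'(2\hat m_\infty-\tfrac\epsilon2).$$

**Proposition 7.** *For $g>1$, $\int_{s_\infty}^{s_1}\omega_{g,1}=[\hbar^{2g-2}]\Lambda$.*

*Proof.* Both sides are polynomial in $Q$, so we may assume $\beta>0$. Put
$$\alpha_i=\hat m_i+\epsilon/2,\qquad n=\hat m_\infty-\hat m_0-\hat m_1-\epsilon/2.$$

*Rationality.* Apply Proposition 6 with a single Fock module, placed at infinity. In the coordinate $x$ we have $J=J_++J_-$, where
$$J_+=\sum_{k\ge0}v_kx^{-k-1},\qquad v_0=\alpha_\infty,\qquad J_-=\frac{\hbar^2}2\sum_{k\geq1}kx^{k-1}\partial_{v_k}.$$
For $k\geq1$ put $M_k=\langle v_k\rangle-\alpha_1$ and $M_{k,g}=[\hbar^{2g}]M_k$. Then $W_g=\sum_{k\ge1}M_{k,g}x^{-k-1}$ near $s_\infty$, for $g>1$.

By (W) and the change of basis following (16), $M_k$ is a rational function of the $\hat m_i$ and ħ, homogeneous of degree one. Its denominator depends only on $(\hat m_\infty,\hbar)$ and is homogeneous and monic in $\hat m_\infty$.

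*Selberg's integral.* Specialize to $\hbar=1$ and $n=N\epsilon_1$ with $N\in\mathbb N$, and take $\hat m_0,\hat m_1$ large and real. Put $a_i=1+2\alpha_i\epsilon_1$, and consider on $[0,1]^N$ the density
$$\varpi=\prod_i\xi_i^{a_0-1}(1-\xi_i)^{a_1-1}\prod_{i<j}|\xi_i-\xi_j|^{2\beta}.$$
Set $v_k=\alpha_1+\epsilon_1\sum_i\xi_i^k$ for $k\geq1$, so that
$$J_+=\frac{\alpha_0}x+\frac{\alpha_1}{x-1}+\sum_i\frac{\epsilon_1}{x-\xi_i}.$$
For a polynomial $f(v)$, the function $T(x)f$ is then rational in $x$. Using $\epsilon_1(\epsilon_1-\epsilon)=1$, its principal part at $\xi_i$ is
$$\varpi^{-1}\,\partial_{\xi_i}\Big(\frac{\varpi f}{x-\xi_i}\Big),$$
which has average zero. Its double-pole coefficients at $0$ and $1$ are $\Delta(\hat m_0)f$ and $\Delta(\hat m_1)f$. So the $\varpi$-average $\mathbb E$ satisfies (W), and $M_k=\epsilon_1\mathbb E\sum_i\xi_i^k$.

Let $\hat m_\infty\to+\infty$ with $N$ and $\hat m_0$ fixed. Rescaling $\xi_i$ by $1/a_1$ shows that $M_k=O(\hat m_\infty^{-k})$. It also gives the asymptotic expansion
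$$-\sum_{k\ge1}\frac{M_k}k\sim\epsilon_1\,\mathbb E\sum_i\log(1-\xi_i)=\epsilon_1\,\partial_{a_1}\log\int\varpi .$$
Selberg's formula [S] states that
$$\int\varpi=\prod_{j=0}^{N-1}\frac{\Gamma(a_0+j\beta)\,\Gamma(a_1+j\beta)\,\Gamma(1+(j+1)\beta)}{\Gamma(a_0+a_1+(N+j-1)\beta)\,\Gamma(1+\beta)}.$$
Stirling's series can be written as
$$\frac{\Gamma'}{\Gamma}\Big(\frac12-\frac z{\epsilon_2}\Big)+\log(-\epsilon_2)\sim-\epsilon_2\big(\Psi'(z+\tfrac{\epsilon_1}2)-\Psi'(z-\tfrac{\epsilon_1}2)\big).$$
The sum over $j$ therefore telescopes, and we obtain
$$-\sum_{k\geq1}M_k/k=\hbar^2\Lambda.\tag{23}$$

With $z=2\hat m_\infty-\epsilon/2$, we have $\Lambda=-(1-e^{-n\partial_z})(1-e^{-(n+2\hat m_0)\partial_z})\Psi'(z)$. So $\hbar^2\Lambda$ and each $M_k$ are series in $1/\hat m_\infty$ with coefficients polynomial in $(\hat m_0,n,\hbar)$. By Zariski density and homogeneity, both (23) and the bound $M_k=O(\hat m_\infty^{-k})$ hold identically as formal series.

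*Return to the curve.* Fix the $\nu_i$ and generic values of $m_0$ and $m_\infty-m_1$. For large $|m_\infty|$, both zeros of $\varphi$ lie in $|x|<\frac12$, and $s_1$ and $s_\infty$ lie on the same sheet over $|x|>\frac12$. Hence
$$\int_{s_\infty}^{s_1}\omega_{g,1}=-\sum_kM_{k,g}/k .$$
This series converges uniformly on large circles in $m_\infty$, and its terms are polynomials in $1/m_\infty$. By the maximum principle it converges uniformly near $m_\infty=\infty$. So (23) gives its Taylor series there. Analytic continuation in the masses completes the proof. ∎

Replacing $\hat m_1$ by $-\hat m_1$ exchanges $s_1$ and $\sigma s_1$. Subtract the two instances of Proposition 7 and use that $\Psi_g$ is even. This shows that $\int_{\sigma s_1}^{s_1}\omega_{g,1}$ is the $m_1$-derivative of the Gauss entry in Theorem C. By (3), it is also $\partial F_g/\partial m_1$.

Möbius symmetry gives the same conclusion for $m_0$ and $m_\infty$. Both $F_g$ and the Gauss entry are homogeneous of degree $2-2g\ne0$, so they are equal.

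### 5.2 The other four curves

For a hypergeometric curve with a pole at infinity, let $A(x)$ be a polynomial whose divisor is the finite part of $D$. Put $G=A(x')/(A(x)(x-x'))$. No nonzero quadratic differential is everywhere $D$-regular. So (7) and (R) give
$$\mathbf P(x)=\hat\varphi+\sum_jt_j\,\partial_{x_j}\Big(G(x,x_j)\,\mathbf W_{z_j}\big|_{t_j=0}-\frac\epsilon2\,\partial_{x_j}G(x,x_j)\Big).$$
Together with (6), this computes all correlators from $(A,\hat\varphi)$ by universal formulas. Hence, if $(A,\hat\varphi)$ converges, the correlators converge away from the limiting zeros and poles. By Cauchy's formula they also converge on diagonals, and $\omega_{g,1}$ converges near any double pole that stays isolated.

**Degenerate Gauss.** Take $\nu_0=Q/2$ and let $m_0\to0$. Then $\hbar^2\Delta(\hat m_0)=m_0(m_0+\epsilon)\to0$, so $\hat\varphi$ tends to that of the degenerate Gauss curve. By (3), the derivatives of $F_g$ in $m_1$ and $m_\infty$ converge. Homogeneity gives the stated formula.

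**Legendre.** Take the same limit at both $0$ and $1$.

For the last two curves, move the pole at $1$ to $L$, take $A=x(1-x/L)$, and let $L\to\infty$.

**Kummer.** Take $\hat m_1=L/2$ and $\hat m_\infty=L/2-\hat m$. Then
$$\hat\varphi\to\hbar^2\Delta(\hat m_0)/x^2+\hat m/x+1/4.$$
This is the Kummer curve with mass $\hat m$ at infinity. Both zeros stay away from the poles, so $F_g$ converges by its definition. In the Gauss formula, the terms whose arguments tend to infinity vanish. The remaining terms are the Kummer entry.

**Bessel.** Keep $\hat m_1$ fixed and take $\hat m_\infty^2=-L/4$. Then
$$\hat\varphi\to\hbar^2\Delta(\hat m_0)/x^2+1/(4x).$$
By (3), $\partial F_g/\partial m_0$ converges, and its limit is $-\frac12\partial_{m_0}\Psi_g^\sharp(2\hat m_0)$. The coefficient of $1/x$ can be absorbed by rescaling $x$, so the Bessel free energy is homogeneous in $m_0$ alone. This completes the proof. ∎

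**Remark.** The proof explains the invariant $\Omega=t+t^{-1}$ that [KO2] found unexpected. The recursion treats a simple pole as a puncture of conformal weight zero. Such a puncture has $\hat m=\pm\epsilon/2$, and these two shifts produce $t$ and $t^{-1}$. Also, each neck contributes $-\Psi_g^\sharp(2\hat m_h)$ to (5). This corresponds to $\Omega=-(t+t^{-1})$, the value proposed in [KO2] for a nondegenerate ring domain.
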